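\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Nbar}{\overline{N}}
\DeclareMathOperator{\ord}{ord}

\title{Multiple zeros of forms along entire curves and a problem of hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove, in every dimension, a second main theorem truncated at level one for many fixed or slowly moving hypersurfaces of bounded degree, with an asymptotically optimal coefficient. We deduce the Green--Griffiths--Lang conjecture for all fibre products of sufficiently many covers of $\Pro^n$ whose branch divisors have bounded degree and are in general position.
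\end{abstract}

\tableofcontents

\section{Introduction and results}

An entire curve in a complex variety is a non-constant holomorphic map from $\C$ to it. Green and Griffiths \cite{GG} and Lang \cite{Lang} made the following prediction.

\begin{conjecture}\label{GGL}
All the entire curves in a projective variety of general type lie in one proper Zariski closed subset.
\end{conjecture}

McQuillan \cite{McQ} settled the case of surfaces with $c_1^2>c_2$, and a proof for all surfaces has just been given by Guo, Hou and Xie \cite{GHX1}. In higher dimension the conjecture is open. There are results for varieties finite over an abelian variety \cite{NWY1}, and for \emph{general} hypersurfaces and complete intersections of \emph{large} degree \cite{DMR,Brotbek,BD,Xie}. Much less is known if one asks about every member of a family of simply connected varieties defined by equations of low degree. Here is a test case.

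\begin{problem}\label{ProbCI}
Let $\Xcal\subset\Pro^{n+q}$ be any smooth complete intersection of the form
\begin{equation}\label{CI}
R_i(x_0,\ldots,x_n,w_i)=0,\qquad i=1,\ldots,q,
\end{equation}
where $2\le\deg R_i\le d$. Does Conjecture \ref{GGL} hold for $\Xcal$ once $q$ is large in terms of $n$ and $d$?
\end{problem}

Suppose for instance that the equations are $w_i^2=F_i(x)$. An entire curve in $\Xcal$ then projects to a curve $f$ in $\Pro^n$ such that all the zeros of each $F_i(f)$ are multiple. To exclude this one needs a lower bound for the number of \emph{distinct} zeros.

Let us fix some notation (see \cite{NW}). For an entire curve in $\Pro^n$, written as $f=(f_0,\ldots,f_n)$ with entire $f_a$ having no common zero, $T(r)$ is the mean of $\log\|f\|$ on the circle $|z|=r$. We write $S(r)$ for any quantity which is $o(T(r))$ as $r\to\infty$ outside a set of finite measure. The counting function of a divisor $\nu$ on $\C$ is $\int_1^r\sum_{|z|<t}\nu(z)\,dt/t$. Given a hypersurface $D=\{F=0\}$, let $N(r,D)$ be the counting function of the zeros of $F(f)$. We write $N^{(s)}(r,D)$ when the multiplicities are truncated at $s$, and $\Nbar=N^{(1)}$.

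The conjecture of Griffiths, in the form of \cite[\S4.10]{NW}, predicts that
$$
\Nbar(r,D)\ge(\deg D-n-1)T(r)-S(r)
$$
when $f$ is Zariski dense and $D$ has simple normal crossings. For $n=1$ this is Nevanlinna's theorem, and the case of surfaces is proved in \cite{GHX2}. For Problem \ref{ProbCI} an asymptotic version turns out to be enough, provided that singular hypersurfaces are allowed.

\begin{problem}\label{ProbSMT}
Let $D_1,\ldots,D_q\subset\Pro^n$ be reduced hypersurfaces in general position, of degrees $d_i\le d$. Does every Zariski dense entire curve satisfy
$$
\sum_{i=1}^q\Nbar(r,D_i)\ge\Big(\sum_{i=1}^q d_i-o(q)\Big)T(r)-S(r),
$$
where $n,d$ are fixed and $q\to\infty$? Is the same true for slowly moving hypersurfaces?
\end{problem}

The main term cannot be larger, because $\Nbar(r,D_i)\le d_iT(r)+S(r)$.

Cartan's theorem \cite{Cartan} for hyperplanes is truncated at level $n$, and so it says nothing about double zeros when $n\ge2$. Ru's theorems for hypersurfaces \cite{Ru1,Ru2} have truncated versions, for fixed and for moving targets, but at a much higher level \cite{AP,DT,DQ}. Truncation at level one is available for semi-abelian varieties \cite{NWY2}, for a general hypersurface of large degree \cite{HVX}, and for curves which are highly ramified over a toric boundary \cite{GW,RW}. For moving targets and $n=1$ it is a deep theorem of Yamanoi \cite{Yamanoi}. See also the recent preprint \cite{DL} for an approach to second main theorems and degeneracy through jet differentials, which we do not use.

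We answer both problems affirmatively, and in Problem \ref{ProbSMT} we replace $\Pro^n$ by an arbitrary subvariety. Let $X\subseteq\Pro^n$ be an irreducible variety of positive dimension. We call hypersurfaces $D_i=\{F_i=0\}$, $1\le i\le q$, \emph{admissible} for $X$ if
\begin{itemize}
\item[(i)] no point of $X$ lies on more than $n$ of them, and
\item[(ii)] no $F_i$ vanishes identically on $X$, and at a general point of each component of $X\cap D_i$ the variety $X$ is smooth and $F_i|_X$ vanishes to order one.
\end{itemize}
For $X=\Pro^n$ this just says that the $D_i$ are reduced and in general position. Throughout, $d_i=\deg F_i$.

\begin{theorem}\label{Main}
There is a constant $C=C(n,d)$ for which the following holds. Let $X\subseteq\Pro^n$ be an irreducible complex variety of positive dimension, and let $D_1,\ldots,D_q$ be admissible for $X$, with $d_i\le d$. Then there is a proper Zariski closed subset $Y\subset X$ such that every entire curve in $X$ not contained in $Y$ satisfies
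$$
\sum_{i=1}^q\Nbar(r,D_i)\ge\Big(\sum_{i=1}^q d_i-C\sqrt q\Big)T(r)-S(r).
$$
\end{theorem}

The constant does not depend on $X$, so one can apply the theorem to any entire curve by taking for $X$ its Zariski closure. A conic and its tangent lines show that neither (ii) nor the set $Y$ can be omitted.

A meromorphic function is \emph{small} if its characteristic is $S(r)$. By a \emph{coefficient field} for $f$ we mean a field $K$ of small functions which contains $\C$, is closed under differentiation, and is algebraically closed in the field of meromorphic functions. Examples are $\C$ and the field of all small functions. The forms over $K$ which vanish on $f$ define a geometrically integral variety of positive dimension, the Zariski closure of $f$ over $K$.

\begin{theorem}\label{Moving}
There is a constant $C'=C'(n,d)$ for which the following holds. Let $f$ be an entire curve in $\Pro^n$, and let $X$ be its Zariski closure over a coefficient field $K$. Let $q\ge2$, and let $D_1,\ldots,D_q$ be defined over $K$ and admissible for $X_{\bar K}$, with $d_i\le d$. Then
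$$
\sum_{i=1}^q\Nbar(r,D_i)\ge\Big(\sum_{i=1}^q d_i-C'\frac{q}{\log q}\Big)T(r)-S(r).
$$
\end{theorem}

Both results come from a bound for tangencies whose constant depends on $n$ alone. Let $\Nbar_2(r,D)$ be the counting function of the multiple zeros of $F(f)$, each taken once.

\begin{theorem}\label{Tangency}
In the situation of Theorem \ref{Main} (for a suitable $Y$) and in that of Theorem \ref{Moving}, one has
$$
\sum_{i=1}^q\Nbar_2(r,D_i)\le c(n)\Big(\sum_{i=1}^q d_i^2\Big)^{1/2}T(r)+S(r).
$$
\end{theorem}

Let us describe the method. A multiple zero is a common zero of a function and its derivative. This is a condition of codimension two on the first jet of $f$, a point of view used on tori and semi-abelian varieties in \cite{CZ,NWY2,GW}. Counting parameters, $q$ such conditions lie on a hypersurface of degree about $\sqrt q$. So either Theorem \ref{Tangency} holds or $f$ solves a differential equation of that degree.

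The usual obstacle at this point is that an equation may have Zariski dense solutions. On surfaces it is overcome in \cite{McQ,GHX1,GHX2} by a study of foliations. We instead repeat the count on the variety defined by the equations already found, keeping control of the degrees as in the polynomial method over varieties (compare \cite{Walsh}). There the two conditions may share a divisor. Such a divisor is invariant in the sense of Darboux, and the curve can meet it only along one further hypersurface, which does not depend on $i$.

Our application to hyperbolicity is the following.

\begin{theorem}\label{Hyperbolic}
There is $q_0=q_0(n,d)$ such that the following statements hold for $q\ge q_0$.
\begin{enumerate}
\item For $X$ and $D_1,\ldots,D_q$ as in Theorem \ref{Main}, the entire curves in $X$ for which no $F_i(f)$ has a simple zero lie in one proper Zariski closed subset of $X$.
\item Let $D_1,\ldots,D_q\subset\Pro^n$ be reduced hypersurfaces of degree at most $d$ in general position. For each $i$ let $\Xcal_i\to\Pro^n$ be a finite cover of degree at least two, with $\Xcal_i$ irreducible, which is \'etale outside $D_i$. Let $\Xcal$ be an irreducible projective variety with a surjective generically finite morphism to $\Pro^n$ which factors rationally through every $\Xcal_i$. Then all the entire curves in $\Xcal$ lie in one proper Zariski closed subset.
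\item Conjecture \ref{GGL} holds for every smooth complete intersection \eqref{CI} with $2\le\deg R_i\le d$.
\end{enumerate}
\end{theorem}

Item 1 is Campana's orbifold version of Conjecture \ref{GGL} (see \cite{CDR,RW}) for boundaries with many components. It allows all multiplicities to equal two, whereas those in \cite{GW,RW} must be large. In Item 2 the covers need not be Galois, and their degrees and singularities are unrestricted. To our knowledge, Theorems \ref{Main} and \ref{Hyperbolic} are new from dimension three on, and Theorem \ref{Moving} from dimension two on. We do not reach the bounded error term predicted by Griffiths, a point lying on several $D_i$ is counted once for each of them, and $q_0$ depends on $d$. All the constants are effective.

\section{Proof of Theorems \ref{Main}, \ref{Moving} and \ref{Tangency}}

We treat the two situations together, putting $K=\C$ in that of Theorem \ref{Main}. After renumbering, $x_0$ does not vanish identically on $X$. We include in $Y$ the zeros on $X$ of $x_0F_1\cdots F_q$, so in both situations $f_0$ and the $F_i(f)$ are not identically zero.

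\subsection{A reduction}

We first dispose of the zeros of high multiplicity. Put
$$
\lambda_i=\log^+\frac{\|f\|^{d_i}}{|F_i(f)|},\qquad \mu_i(z)=\ord_zF_i(f),
$$
and let $m(r,D_i)$ be the mean of $\lambda_i$ on $|z|=r$. Jensen's formula gives
\begin{equation}\label{FMT}
d_iT(r)\le m(r,D_i)+N(r,D_i)+O(1),
\end{equation}
with equality up to $O(1)$ if $K=\C$. The letter $\Lambda$ will denote non-negative functions whose mean on $|z|=r$ is $S(r)$, and $\nu$ will denote effective divisors with counting function $S(r)$. For $a\in K$, the function $\log^+|a|$ and the divisor of poles of $a$ are of this kind.

Given $n+1$ of the indices, (i) and the Nullstellensatz express a power of each $x_a$, modulo the ideal of $X$, as a homogeneous combination over $K$ of the corresponding $F_i$. Evaluate at $f$, and at a point $z$ choose $a$ with $|f_a(z)|$ maximal. We find $\Lambda$ and $\nu$ such that
\begin{equation}\label{Position}
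\#\{i:\lambda_i(z)>\Lambda(z)\}\le n,\qquad \#\{i:\mu_i(z)>\nu(z)\}\le n.
\end{equation}

The next lemma is a crude form of Cartan's Wronskian argument \cite{Cartan}, combined with Steinmetz's device for moving targets \cite{Steinmetz}. Put $h=\binom{n+d}{n}$.

\begin{lemma}\label{Wronskian}
Let $I$ be a set of indices for which the $d_i$ have a common value $d'$. Let $0\ne L_0\subseteq L_1\subseteq K$ be finite dimensional $\C$-vector spaces with $\dim L_1\le2\dim L_0$, such that $aL_0\subseteq L_1$ for every coefficient $a$ of every $F_i$, $i\in I$. Then for $s\ge h\dim L_1$,
$$
\sum_{i\in I}\big(m(r,D_i)+N(r,D_i)-N^{(s)}(r,D_i)\big)\le 2nhd\,T(r)+S(r).
$$
\end{lemma}

\begin{proof}
Let $U$ be the $\C$-span of the products of an element of $L_1$ and a monomial of degree $d'$ in $f$. Put $u=\dim U$ and $t=\dim L_0$, so that $u\le s$ and $u\le2ht$. Let $W\not\equiv0$ be the Wronskian of a basis of $U$. For $i\in I$ choose a basis $\phi_{i1},\ldots,\phi_{iu}$ of $U$ whose first $t$ elements span $L_0F_i(f)$. Its Wronskian is a non-zero constant multiple of $W$.

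Up to a constant, $W/(\phi_{i1}\cdots\phi_{iu})$ equals $\det(\psi_j^{(l)}/\psi_j)$, where $\psi_j=\phi_{ij}/f_0^{d'}$. By the lemma on the logarithmic derivative its modulus is at most $\exp\Lambda$. Moreover $|\phi_{ij}|\le\|f\|^{d'}\exp\Lambda$ for all $j$, and $|\phi_{ij}|\le\|f\|^{d'}\exp(\Lambda-\lambda_i)$ for $j\le t$. Enlarging $\Lambda$, we get
\begin{equation}\label{Arch}
t\max_{i\in I}\lambda_i\le d'u\log\|f\|-\log|W|+\Lambda.
\end{equation}
We also have
\begin{equation}\label{NonArch}
t\max_{i\in I}(\mu_i(z)-s)^+\le\ord_zW+\nu(z).
\end{equation}
Indeed, if no element of $L_1$ has a pole at $z$, then all the entries of the Wronskian matrix of the $\phi_{ij}$ are holomorphic at $z$, and those in the first $t$ columns have order at least $(\mu_i(z)-s)^+$. Otherwise let $p\ge1$ be the largest order of a pole at $z$ in $L_1$. The same inspection gives $\ord_zW\ge t\mu_i(z)^+-u(p+u)$, and we can take $\nu(z)=2u^2p$.

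Add the mean of \eqref{Arch} to the counting function of \eqref{NonArch}. The terms involving $W$ cancel up to $O(1)$ by Jensen's formula, so the right side is $d'uT(r)+S(r)$. By \eqref{Position}, the sums of $\lambda_i$ and of $(\mu_i-s)^+$ over $I$ are at most $n$ times their maxima, up to terms $q\Lambda$ and $q\nu$. The lemma follows since $nd'u/t\le2nhd$.
\end{proof}

\begin{lemma}\label{Reduction}
Theorem \ref{Tangency} implies Theorems \ref{Main} and \ref{Moving}.
\end{lemma}

\begin{proof}
Suppose that the indices are divided into $k$ sets, to each of which Lemma \ref{Wronskian} applies with the same $s$. Since $N^{(s)}\le\Nbar+s\Nbar_2$, Inequality \eqref{FMT} and Theorem \ref{Tangency} give
\begin{equation}\label{Blocks}
\sum_{i=1}^q\big(d_iT(r)-\Nbar(r,D_i)\big)\le\big(2nhdk+s\,c(n)\,d\sqrt q\big)T(r)+S(r).
\end{equation}
If $K=\C$, group the indices by degree and take $L_0=L_1=\C$. Then $k\le d$ and $s=h$, which proves Theorem \ref{Main}.

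In general let $b=\max\{1,\lfloor(\log_2q)/(16h)\rfloor\}$, and divide the indices into $k\le q/b+d$ sets, each consisting of at most $b$ indices with the same degree. The forms in one set have at most $\gamma=bh$ coefficients. Let $L(p)$ be the $\C$-span of the monomials of degree at most $p$ in these coefficients. We have $\dim L(0)=1$ and
$$
\dim L(4\gamma)\le\binom{5\gamma}{\gamma}\le(5^5/4^4)^\gamma<2^{4\gamma}.
$$
So $\dim L(p+1)\le2\dim L(p)$ for some $p<4\gamma$. We take $L_0=L(p)$, $L_1=L(p+1)$ and $s=h\,16^{bh}\le h\,16^hq^{1/4}$. The coefficient on the right of \eqref{Blocks} is then $O(q/\log q)$, with a constant depending only on $n$ and $d$.
\end{proof}

\subsection{Setup of the proof}

It remains to prove Theorem \ref{Tangency}. From now on we set $x_0=1$, and keep the names $X$ and $F_i$ for the affine variety and the dehomogenized polynomials. Put $\ell=2n$, let $(x,y)=(x_1,\ldots,x_n,y_1,\ldots,y_n)$ be coordinates on $\A^\ell$, and let $\pi(x,y)=x$. We write
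$$
\Delta=\Big(\sum_{i=1}^qd_i^2\Big)^{1/2}.
$$
The heart of the matter is a purely algebraic statement.

\begin{proposition}\label{Key}
Let $X\subseteq\A^n$ be an irreducible complex variety of positive dimension. Let $F_i\in\C[x]$ and $G_i\in\C[x,y]$ have degree at most $d_i$, and assume that the $F_i$ satisfy {\upshape(ii)}. Then there is a proper closed subset $Y\subset X$ as follows.

For each irreducible variety $V\subseteq\A^\ell$ with $\pi(V)\subseteq X$ and $\pi(V)\not\subseteq Y$, there is a polynomial $P$ of degree at most $c_1(n)\Delta$, not identically zero on $V$, such that for all $i$ and all $\zeta\in V$,
$$
P(\zeta)\ne0\ \text{ and }\ F_i(\zeta)=G_i(\zeta)=0\quad\Longrightarrow\quad G_i\in F_i\,\Ocal_{V,\zeta}.
$$
\end{proposition}

Let us deduce Theorem \ref{Tangency}. Put $g=(f_1/f_0,\ldots,f_n/f_0)$ and
$$
G_i=F_i^{\partial}+\sum_{a=1}^ny_a\frac{\partial F_i}{\partial x_a},
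$$
where $F_i^\partial$ is obtained by differentiating the coefficients of $F_i$. Thus $G_i(g,g')=(F_i(g))'$. Let $V\subseteq\A^\ell_K$ be the variety with coordinate ring $K[g,g']$. It is geometrically integral because $K$ is algebraically closed in the field of meromorphic functions. In $K[V]$ consider the ideals
$$
\mathfrak b_i=(G_i)+\{B: BG_i\in(F_i)\}.
$$
At a geometric point $\zeta$ of the zero set of $\mathfrak b_i$ we have $F_i(\zeta)=G_i(\zeta)=0$, and $F_i$ does not divide $G_i$ in the local ring.

The field $\bar K$ has the cardinality of the continuum, so it is isomorphic to $\C$ and Proposition \ref{Key} holds over it. In the situation of Theorem \ref{Moving}, $\pi(V)$ is dense in $X$. In that of Theorem \ref{Main}, we add to the exceptional set the closure of the set $Y$ of the proposition, which does not depend on $f$. In both cases we get a polynomial $P$ of degree at most $c_1(n)\Delta$, non-zero on $V$, which vanishes on the zero sets of all the $\mathfrak b_i$. These vanishing conditions are linear and defined over $K$, so we can take $P\in K[x,y]$.

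By the Nullstellensatz there are $k\ge1$ and $A_i,B_i,C_i\in K[x,y]$ such that in $K[V]$
\begin{equation}\label{Identities}
P^k=C_iG_i+B_i,\qquad B_iG_i=A_iF_i.
\end{equation}
Discard the poles of the coefficients of all these polynomials, and the support of the divisor $\nu$ in \eqref{Position}. These points have counting function $S(r)$. Let $z$ be any other point with $f_0(z)\ne0$ at which $F_i(g)$ has a multiple zero. The function
$$
B_i(g,g')\,\frac{(F_i(g))'}{F_i(g)}=A_i(g,g')
$$
is holomorphic at $z$, while the logarithmic derivative has a pole. Hence $B_i(g,g')$ vanishes at $z$. So does $G_i(g,g')$, and therefore so does $P(g,g')$, by \eqref{Identities}.

The function $P(g,g')$ is not identically zero. Each $g_a$ has characteristic at most $T(r)+O(1)$ and each $g_a'$ at most $2T(r)+S(r)$. So the zeros of $P(g,g')$ have counting function at most $3n(\deg P)T(r)+S(r)$. Those of $f_0$ contribute at most $T(r)+O(1)$. By \eqref{Position}, a point which has not been discarded is a zero of at most $n$ of the $F_i(f)$. Thus
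$$
\sum_{i=1}^q\Nbar_2(r,D_i)\le n\big(3nc_1(n)\Delta+1\big)T(r)+S(r),
$$
which is Theorem \ref{Tangency}. The rest of this section is devoted to Proposition \ref{Key}.

\subsection{Bounding Hilbert functions}

For a closed set $Z\subseteq\A^\ell$, let $H_Z(k)$ be the dimension of the space of functions on $Z$ given by polynomials of degree at most $k$. If $Z$ has pure dimension $e$, a theorem of Chardin \cite{Chardin} states that
\begin{equation}\label{Upper}
H_Z(k)\le\deg Z\cdot\binom{k+e}{e}\qquad(k\ge1).
\end{equation}
We need a matching lower bound, which starts at a value of $k$ governed by the degrees of the equations and not by $\deg Z$. Say that $Z$ has \emph{complexity at most $\kappa$}, for a positive integer $\kappa$, if it is an irreducible component of the zero set of a family of polynomials of degree at most $\kappa$. We begin with a standard application of multiplier ideals, for which we refer to \cite[Chapter 9]{Laz}.

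\begin{lemma}\label{Equations}
Let $Z$ have complexity at most $\kappa$ and codimension $c$. There are polynomials $Q_1,\ldots,Q_c$ of degree at most $\ell\kappa$ which vanish on $Z$ and have independent differentials at a general point of $Z$.
\end{lemma}

\begin{proof}
We may assume $c\ge1$. Homogenize the given equations in degree $\kappa$. They generate an ideal sheaf $\mathfrak a$ on $\Pro^\ell$ with $\mathfrak a(\kappa)$ globally generated. Let $\tau\le c$ be the log canonical threshold of $\mathfrak a$ at the generic point of $Z$, and let $\Jcal$ be the multiplier ideal of $\mathfrak a^\tau$. Near that point the zero set of $\mathfrak a$ is $Z$, and the pair is log canonical but not klt. So there $\Jcal$ is a non-trivial radical ideal, that is, the ideal of $Z$.

Nadel's vanishing theorem gives $H^j(\Pro^\ell,\Jcal(k))=0$ for $j>0$ and $k+\ell+1>\tau\kappa$. In particular $H^j(\Pro^\ell,\Jcal(\ell\kappa-j))=0$ for $1\le j\le\ell$. By Castelnuovo--Mumford regularity, $\Jcal(\ell\kappa)$ is globally generated. Among its sections we choose a regular system of parameters at the generic point of $Z$.
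\end{proof}

The next estimate is of the type proved by Chardin and Philippon \cite{CP}.

\begin{lemma}\label{Lower}
Let $Z$ have complexity at most $\kappa$, dimension $e$ and degree $\delta$. For $k\ge\ell^2\kappa$ we have
$$
H_Z(k)\ge\delta\binom{k-\ell^2\kappa+e}{e}.
$$
\end{lemma}

\begin{proof}
This is clear if $Z=\A^\ell$. Otherwise take the $Q_a$ of Lemma \ref{Equations}, and general affine coordinates $t_1,\ldots,t_e,v_1,\ldots,v_c$ on $\A^\ell$. The subspace $t=0$ meets $Z$ in $\delta$ distinct points $p_1,\ldots,p_\delta$, at each of which $\det(\partial Q_a/\partial v_b)\ne0$. For each $j$ write
$$
Q_a(0,v)=\sum_{b=1}^cM_{jab}(v)\,\big(v_b-v_b(p_j)\big),\qquad\deg M_{jab}\le\ell\kappa,
$$
and put $E_j=\det(M_{jab})_{a,b}$. Then $\deg E_j\le\ell^2\kappa$, and $E_j(p_j)\ne0$ since this value is the Jacobian. For $l\ne j$ the matrix evaluated at $p_l$ kills $p_l-p_j$, so $E_j(p_l)=0$.

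We claim that the $t^\alpha E_j$ with $|\alpha|\le k-\ell^2\kappa$ are linearly independent on $Z$. Consider a sum $\sum_lA_l(t)E_l$ with the $A_l$ not all zero, and choose $j$ for which $A_j$ has the least order at $t=0$. The functions $t_1,\ldots,t_e$ are local coordinates on $Z$ at $p_j$. At that point $A_jE_j$ has strictly smaller order than all the other terms, so the sum is not zero.
\end{proof}

\subsection{A criterion for showing that $F_i$ divides $G_i$}

We keep the hypotheses of Proposition \ref{Key}. An irreducible variety $Z'\subseteq\A^\ell$ is said to \emph{dominate} $X$ if the Zariski closure of $\pi(Z')$ equals $X$. The criterion is Lemma \ref{Step} below, and condition (ii) enters through the following observation.

\begin{lemma}\label{Squarefree}
Let $Z'\subseteq Z\subseteq\A^\ell$ be irreducible varieties, with $Z'$ dominating $X$. Let $\zeta\in Z'$ be a point near which $Z$ is smooth and $\pi|_Z$ has constant rank. Then $F_i$ has no repeated factor in $\Ocal_{Z,\zeta}$.
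\end{lemma}

\begin{proof}
Suppose that $F_i=w^2u$ with $w(\zeta)=0$. By the constant rank theorem, $\pi$ maps a small Euclidean neighbourhood of $\zeta$ in $Z$ onto a locally closed submanifold $M\subseteq\C^n$, and has a holomorphic section over $M$ passing through $\zeta$. Pulling back by this section, we get $F_i|_M=w_0^2u_0$ with $w_0(\pi(\zeta))=0$.

The map $Z'\to X$ is a submersion on a dense open subset of $Z'$. Hence $X\cap M$ contains non-empty open subsets of $X$ arbitrarily close to $\pi(\zeta)$. It follows that the analytic germ of $X\cap M$ at $\pi(\zeta)$ has an irreducible component $X'$ of dimension $\dim X$. The set $X'\cap\{w_0=0\}$ is non-empty, has dimension at least $\dim X-1$, and lies in $\{F_i=0\}$. By (ii) it contains a point at which $X$ is smooth and $F_i|_X$ has non-zero differential. Near such a point $X=X'\subseteq M$, so $F_i|_X=w_0^2u_0$ has zero differential there, which is absurd.
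\end{proof}

\begin{lemma}\label{Step}
Let $Z$ have complexity at most $\kappa$, where $\kappa\ge\Delta$. There is a polynomial $P_Z$ of degree at most $2^{\ell+1}\ell^2\kappa$, not identically zero on $Z$, as follows. If $\zeta$ lies on an irreducible subvariety of $Z$ dominating $X$, and if $P_Z(\zeta)\ne0$ and $F_i(\zeta)=G_i(\zeta)=0$, then $G_i\in F_i\,\Ocal_{Z,\zeta}$.
\end{lemma}

\begin{proof}
If no subvariety of $Z$ dominates $X$, take $P_Z=1$. Otherwise no $F_i$ vanishes identically on $Z$. Let $e$ and $\delta$ be the dimension and the degree of $Z$, and take $Q_1,\ldots,Q_c$ from Lemma \ref{Equations}.

Let $J_1$ be a $c\times c$ minor of the Jacobian matrix of the $Q_a$ which is not identically zero on $Z$. Let $J_2$ be a minor of $(\partial Q_a/\partial y_b)$ which is not identically zero on $Z$ and has the largest possible size; an empty minor equals $1$. Then $J=J_1J_2$ has degree at most $2\ell^2\kappa$. On $Z\cap\{J\ne0\}$ the variety $Z$ is smooth, with tangent space the common kernel of the $dQ_a$. The kernel of $d(\pi|_Z)$ is thus the kernel of $(\partial Q_a/\partial y_b)$, and so $\pi|_Z$ has constant rank on this open set.

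Let $U_i$ be the union of the components of $Z\cap\{F_i=0\}$ on which $G_i$ is not identically zero, and put $\Sigma_i=U_i\cap\{G_i=0\}$. Either $\Sigma_i$ is empty, or it has pure dimension $e-2$ and degree at most $d_i^2\delta$, by B\'ezout's inequality. We claim that some polynomial $P_0$ of degree at most $k=2^\ell\ell^2\kappa$ vanishes on all the $\Sigma_i$ but not on $Z$. If $e<2$, take $P_0=1$. If $e\ge2$, then \eqref{Upper} and Lemma \ref{Lower} give
$$
\sum_{i=1}^qH_{\Sigma_i}(k)\le\delta\Delta^2\frac{(2k)^{e-2}}{(e-2)!}<\delta\frac{(k/2)^e}{e!}\le H_Z(k),
$$
because $k\ge2\ell^2\kappa\ge e$ and $k^2>4^{e-1}e^2\Delta^2$. This proves the claim.

Put $P_Z=JP_0$, and let $\zeta$ be as in the statement. Since $\zeta\notin\Sigma_i$ and $G_i(\zeta)=0$, we have $\zeta\notin U_i$. So $G_i$ vanishes on every component of $Z\cap\{F_i=0\}$ through $\zeta$. As $J(\zeta)\ne0$, the ring $\Ocal_{Z,\zeta}$ is factorial, and $F_i$ has no repeated factor in it by Lemma \ref{Squarefree}. Hence $F_i$ divides $G_i$.
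\end{proof}

\subsection{Completion of the proof}

We now prove Proposition \ref{Key}. Put $\kappa_j=(2^{\ell+1}\ell^2)^j\lceil\Delta\rceil$. We construct finite families $\Gcal_0,\ldots,\Gcal_{\ell+1}$ of closed subsets of $\A^\ell$, such that the members of $\Gcal_j$ are zero sets of polynomials of degree at most $\kappa_j$.

Start with $\Gcal_0=\{\A^\ell\}$. For $j\le\ell$ and each irreducible component $Z$ of a member of $\Gcal_j$, fix a polynomial $P_{Z,j}$ given by Lemma \ref{Step} with $\kappa=\kappa_j$. Let $\Gcal_{j+1}$ consist of all the sets
$$
\Gamma\cap\bigcap_{Z\in\mathcal Z}\{P_{Z,j}=0\},
$$
where $\Gamma\in\Gcal_j$ and $\mathcal Z$ is any set of irreducible components of $\Gamma$.

Only finitely many $Z$ occur in this construction. For each of them consider the irreducible components $Z'$ of $Z\cap\pi^{-1}(X)$ which do not dominate $X$, and let $Y$ be the union of the closures of all these $\pi(Z')$. It is a proper closed subset of $X$.

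Let $V$ be as in the proposition. We claim that for some $j\le\ell$ there is a component $Z\supseteq V$ of a member of $\Gcal_j$ such that $P_{Z,j}$ is not identically zero on $V$. Suppose not. Put $\Gamma_0=\A^\ell$, and obtain $\Gamma_{j+1}\in\Gcal_{j+1}$ from $\Gamma_j$ by taking for $\mathcal Z$ the set of all components of $\Gamma_j$ which contain $V$. Then $V\subseteq\Gamma_j$ for all $j\le\ell+1$. A component of $\Gamma_{j+1}$ containing $V$ lies in some $Z\in\mathcal Z$, and differs from $Z$ because $P_{Z,j}$ vanishes on it. By induction, the components of $\Gamma_j$ containing $V$ have dimension at most $\ell-j$. For $j=\ell+1$ this is impossible.

Take $Z$ and $j$ as in the claim, and $P=P_{Z,j}$. Then
$$
\deg P\le\kappa_{\ell+1}\le2\,(2^{\ell+1}\ell^2)^{\ell+1}\Delta.
$$
The variety $V$ lies in a component of $Z\cap\pi^{-1}(X)$, and this component dominates $X$ because $\pi(V)\not\subseteq Y$. So Lemma \ref{Step} applies at every point $\zeta\in V$, and divisibility in $\Ocal_{Z,\zeta}$ implies divisibility in its quotient $\Ocal_{V,\zeta}$. This proves Proposition \ref{Key} and hence Theorem \ref{Tangency}. Lemma \ref{Reduction} now gives Theorems \ref{Main} and \ref{Moving}.

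\section{Proof of Theorem \ref{Hyperbolic}}

In this section $K=\C$ and the $F_i$ are again homogeneous.

\subsection{Curves that lift to a cover}

A curve which lifts to a non-Galois cover can meet the branch divisor transversally. We show that it must nevertheless miss a fixed proportion of the expected intersection points. The first step of the proof is a form of the positivity of covers of $\Pro^n$ found by Lazarsfeld \cite{LazBarth}.

\begin{lemma}\label{Lift}
Let $\Xcal_i\to\Pro^n$ and $D_i$ be as in Item 2. There is a proper closed subset $Y_i\subset\Pro^n$ such that every entire curve $f$ in $\Pro^n$ which lifts to $\Xcal_i$ and is not contained in $Y_i$ satisfies
$$
d_iT(r)-\Nbar(r,D_i)\ge\frac{1}{2n}T(r)-O(1).
$$
\end{lemma}

\begin{proof}
Let $M$ be a projective resolution of $\Xcal_i$ which is an isomorphism over $\Omega=\Pro^n\setminus D_i$. Let $\rho:M\to\Pro^n$ be the induced map, $\delta\ge2$ its degree, and $H=\rho^*\Ocal(1)$.

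We first show that $K_M+nH$ has a non-zero section. By Kawamata--Viehweg vanishing, $\chi(K_M+tH)=h^0(K_M+tH)$ for $t\ge1$. If there were no section, this polynomial in $t$ would vanish at $1,\ldots,n$, and so it would equal $\delta(t-1)\cdots(t-n)/n!$. By Riemann--Roch the coefficient of $t^{n-1}$ is $K_M\cdot H^{n-1}/(2(n-1)!)$, so we would get $K_M\cdot H^{n-1}=-(n+1)\delta$. The preimage of a general line is a smooth connected curve by Bertini's theorem. Its canonical degree would be $(K_M+(n-1)H)\cdot H^{n-1}=-2\delta<-2$, which is impossible.

Fix such a section $\omega$, and let $Y_i$ be the union of $D_i$ and the image of the zeros of $\omega$. Over $\Omega$ we have $K_M=\rho^*\Ocal(-n-1)$, so $\omega$ defines a holomorphic section $\eta$ of $\rho^*\Ocal(-1)$ on $\rho^{-1}(\Omega)$. For the Fubini--Study metrics and volume form $dv$, the measure $\|\eta\|^2\rho^*dv$ extends to a smooth form on $M$. Hence $\eta$ is square integrable.

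The function $\beta(x)=|F_i(x)|/\|x\|^{d_i}$ is Lipschitz on $\Pro^n$ and vanishes on $D_i$. So each $x\in\Omega$ is the centre of a coordinate ball in $\Omega$ whose radius is a fixed multiple of $\beta(x)$. The cover is trivial over this ball, and the mean value inequality gives $\|\eta\|\le A\,(\beta\circ\rho)^{-n}$ for a constant $A$.

The curve $f$ lifts to $M$. Write the pull-back of $\eta$ as $\psi\cdot(f_0,\ldots,f_n)$. Then $\psi$ is a non-zero meromorphic function and
\begin{equation}\label{Psi}
|\psi|\,\|f\|\le A\,\beta(f)^{-n}.
\end{equation}
Thus $\psi$ has poles only at zeros of $F_i(f)$, and at a zero of order $\mu$ the pole has order at most $n\mu$.

There is no pole at a simple zero $z$. Indeed, $f$ then meets $D_i$ transversally at a smooth point. Take a polydisc $B$ around $f(z)$ in which $D_i$ is a coordinate hyperplane. The image of a small circle around $z$ generates the fundamental group of $B\setminus D_i$, and the lift of $f$ lifts it to a closed loop. So the component of $\rho^{-1}(B\setminus D_i)$ containing this loop maps isomorphically onto $B\setminus D_i$. On it $\eta$ is holomorphic and square integrable, and therefore extends holomorphically to $B$.

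In all cases, then, the pole has order at most $2n(\mu-1)$. Jensen's formula and \eqref{Psi} give
$$
T(r)\le n\,m(r,D_i)+2n\big(N(r,D_i)-\Nbar(r,D_i)\big)+O(1).
$$
The lemma follows from $m(r,D_i)\ge0$ and the equality in \eqref{FMT}.
\end{proof}

\subsection{Completion of the proof}

Let $C=C(n,d)$ be the constant of Theorem \ref{Main}.

A curve as in Item 1 which is not contained in $Y$ has $\Nbar(r,D_i)\le\frac12d_iT(r)+O(1)$ for all $i$. Theorem \ref{Main} then gives $q/2\le C\sqrt q$, so there is no such curve if $q>4C^2$.

For Item 2, let $Y\subset\Pro^n$ be given by Theorem \ref{Main}. Remove from $\Xcal$ the preimage of $Y\cup Y_1\cup\cdots\cup Y_q$, the locus where $\Xcal\to\Pro^n$ is not quasi-finite, and the indeterminacy loci of the maps to the $\Xcal_i$. Together these form a proper closed subset. An entire curve not contained in it projects to an entire curve $f$ in $\Pro^n$, and $f$ lifts to each $\Xcal_i$ because $\Xcal_i$ is projective. By Lemma \ref{Lift} and Theorem \ref{Main},
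$$
\frac{q}{2n}T(r)\le\sum_{i=1}^q\big(d_iT(r)-\Nbar(r,D_i)\big)+O(1)\le C\sqrt q\,T(r)+S(r).
$$
This is impossible if $q>4n^2C^2$.

Finally let $\Xcal$ be a smooth complete intersection \eqref{CI}, with $q\ge2$. It is irreducible, and the $dR_i$ are independent at each of its points. The form $R_i$ contains a pure power of $w_i$. Otherwise the point whose only non-zero coordinate is $w_i$ would lie on $\Xcal$, and $dR_j$ would vanish there for $j\ne i$.

Hence $\Xcal$ is finite over $\Pro^n$ and maps onto each hypersurface $\Xcal_i=\{R_i=0\}\subset\Pro^{n+1}$. It follows that $\Xcal_i$ is irreducible, and so is $R_i$, since $dR_i\ne0$ on $\Xcal$. The finite map $\Xcal_i\to\Pro^n$ has degree at least two. It is \'etale outside the reduced zero set $D_i$ of the discriminant of $R_i$ with respect to $w_i$, and $\deg D_i\le d(d-1)$.

Suppose that a point $x$ lies on $n+1$ of the $D_i$. For these indices choose a multiple root $w_i$ of $R_i(x,\cdot)$, and for the others choose any root. At the resulting point of $\Xcal$, the corresponding $n+1$ differentials $dR_i$ involve only $dx_0,\ldots,dx_n$, and they annihilate the vector $x$ by Euler's identity. They are therefore dependent, contrary to smoothness. So the $D_i$ are in general position, and Item 3 follows from Item 2 with $d(d-1)$ in place of $d$.

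\end{document}
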